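\documentclass{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ol}{\overline}
\newcommand{\imp}{\mathrm{imp}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\eord}{e_{\mathrm{ord}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
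\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Iwasawa theory for even symmetric powers of non-CM modular forms at ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform without complex multiplication and let $p$ be an ordinary prime at which $f$ has large residual image. For every even symmetric power of $f$, twisted by a Dirichlet character of critical parity that is trivial at $p$, we prove under mild local hypotheses that the characteristic ideal of the Selmer group over the cyclotomic $\ZZ_p$-extension divides the $p$-adic $L$-function. No twist is needed for $\Sym^m$ with $m\equiv2\pmod4$. The result holds more generally for self-dual automorphic Galois representations of any odd dimension. This is the half of the Main Conjecture that is usually proved with an Euler system, and we do not use one. After tame variables are added, the algebraic $p$-adic $L$-function becomes irreducible, and the divisibility can then be checked near the trivial zero, where it follows from an Eisenstein congruence.
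\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight $k\ge2$ with $p$-adic Galois representation $V_f$, and put $V_m=\Sym^mV_f\otimes(\det V_f)^{-\lfloor m/2\rfloor}$. If $f$ has complex multiplication, $V_m$ is a sum of representations of dimension at most two. Harron and Lei \cite{HL} used this at non-ordinary primes to construct $p$-adic $L$-functions for every $m$, to study their trivial zeroes, and to show that the characteristic ideals of their Selmer groups divide the corresponding $p$-adic $L$-functions; see also \cite{HP}. Without complex multiplication $V_m$ is irreducible. The same divisibility has then been obtained from Euler systems, under various hypotheses, for $m=1$ by Kato \cite{Ka} and for $m=2,3$ by Loeffler--Zerbes \cite{LZ1,LZ2,LZ3}; see \cite{BLV,KRV} for further results with $m=2$. For $m\ge4$ we know of no earlier case. Newton and Thorne \cite{NT2} prove the vanishing of adjoint Bloch--Kato Selmer groups, which applies to even symmetric powers, but their theorem does not involve $L$-values. This article treats all even $m$ at ordinary primes. The general statement is Theorem~\ref{thm:main}, and for elliptic curves it gives the following.

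\begin{theorem}\label{thm:intro}
Let $f$ correspond to an elliptic curve over $\QQ$ without complex multiplication. Let $n\ge1$ and let $\eta$ be a Dirichlet character with $\eta(-1)=(-1)^{n+1}$, for instance the trivial character if $n$ is odd. For all but finitely many primes $p$ with $a_p(f)\ne0,\pm1$ and $\eta(p)=1$, the Greenberg Selmer group of the Tate dual of $V_{2n}\otimes\eta$ over the cyclotomic $\ZZ_p$-extension is cotorsion, and its characteristic ideal divides the $p$-adic $L$-function of $V_{2n}\otimes\eta$.
\end{theorem}

The $p$-adic $L$-function here has the correct Euler factors at the bad primes. We do not prove the opposite divisibility, and the method as it stands needs both ordinarity and the condition $\eta(p)=1$. We use Arthur's classification \cite{Ar}, and so depend on whatever that work depends on.

Section~\ref{sec:not} fixes notation and Section~\ref{sec:sym} states our hypotheses. In Section~\ref{sec:an} we construct, for each finite set $Q$ of auxiliary primes, a $p$-adic $L$-function $L_Q$ that also interpolates twists ramified at $Q$. We construct as well a family of Klingen Eisenstein series on $\mathrm{Sp}(2n+2)$ whose constant terms are essentially multiples of $L_Q$. Both come from the doubling method, in the form developed in \cite{BS,EHLS,Liu1,LiR}. In Section~\ref{sec:alg} we define the algebraic counterpart $a_Q$ of $L_Q$ and choose $Q$ so that its leading form is irreducible. This uses the transverse conditions and core vertices of Mazur--Rubin \cite{MR}. In Section~\ref{sec:exc} we let the auxiliary primes tend $p$-adically to $1$, as in the Taylor--Wiles method, and obtain power series $a_\infty$ and $L_\infty$ in several variables. Ribet's method \cite{Ri} shows that zeroes of $L_\infty$ near the trivial zero are zeroes of $a_\infty$. Such an implication normally gives lower bounds for Selmer groups. Since $a_\infty$ is irreducible, it gives here the upper bound $a_\infty\mid L_\infty$.

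Klingen congruences were applied to the symmetric square by Urban \cite{Ur}. The usual difficulty with them is to show that the Eisenstein series does not vanish where its constant term does. We need this only at the trivial zero, where it is a local computation. The use of a trivial zero to produce cusp forms goes back to \cite{DDP}. Tame variables appear in \cite{Ku,KN}, and patching with ultrafilters is due to Scholze \cite{Sc}.

\section{Notation and conventions}\label{sec:not}

\subsection{Characters and Iwasawa algebras}
We fix an odd prime $p$ and an isomorphism $\mathbb C\cong\ol\QQ_p$. Let $E/\QQ_p$ be a sufficiently large finite extension, with integers $\OO$, uniformiser $\varpi$ and residue field $\FF$. Frobenius elements $\mathrm{Fr}_\ell$ are geometric and correspond to uniformisers in class field theory. The cyclotomic character is $\cyc$ and its reduction is $\omega$. Local $\gamma$-factors are taken with respect to the standard additive character $\psi$. A superscript on an $L$-function lists the omitted Euler factors.

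Let $\Gamma=1+p\ZZ_p=\Gal(\QQ_\infty/\QQ)$ and $\Lambda=\OO[[\Gamma]]=\OO[[X]]$, where $1+X$ is the group element $1+p$. Let $Q$ be a finite set of primes $q\equiv1\pmod p$, each equipped with a quotient $\Delta_q=\langle\tau_q\rangle\neq1$ of $\FF_q^\times$ of $p$-power order. Put
\[\Delta_Q=\prod_{q\in Q}\Delta_q,\qquad\Gamma_Q=\Gamma\times\Delta_Q,\qquad\Lambda_Q=\OO[[\Gamma_Q]].\]
We regard $\Gamma_Q$ as a quotient of $\widehat\ZZ^\times=\mathbb A^\times/\QQ^\times\mathbb R_{>0}$, and hence of $G_\QQ$. For a prime $v$, let $[v]\in\Gamma_Q$ be the image of $v\in\QQ_v^\times$. An element of $\Lambda_Q$ is determined by its values at the finite order characters ramified at $p$. By compactness, a sequence in $\Lambda_Q$ converges as soon as these values do.

\subsection{Siegel modular forms}\label{sec:siegel}
Let $G_N=\mathrm{Sp}(2N)$, with Siegel parabolic $P$, and write
\[m(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\quad n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad\bar n(b)={}^tn(b),\quad w_N=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
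The Borel subgroup consists of the $m(a)n(b)$ with $a$ upper triangular. We identify a holomorphic form of weight $(k_1\ge\dots\ge k_N)$ with its highest weight coordinate, so that it has scalar Fourier coefficients $c(\beta)$. A $p$-adic form is a function on the Igusa tower, with coefficients in a $p$-adic ring of integers or in a quotient of one. Up to a power of $p$, a holomorphic form fixed by all $n(b)\in G_N(\ZZ_p)$ defines a $p$-adic form. We use the following facts.

\begin{enumerate}
\item[(S1)] (The $q$-expansion principle; see \cite{Hi}.) A $p$-adic form is divisible by $\varpi^c$ if and only if its Fourier coefficients are. The group $G_N(\mathbb A^{p,\infty})$ acts on $p$-adic forms, and we call the images of a form its \emph{tame translates}. A form is cuspidal if and only if all its tame translates have $c(\beta)=0$ for singular $\beta$.

\item[(S2)] (Hida theory \cite{Hi,Pi}.) Consider forms fixed by the $\ZZ_p$-points of the unipotent radical of the Borel subgroup. If the diagonal elements $m(u)\in G_N(\ZZ_p)$ act on a classical form by $\epsilon(u)$, its $p$-adic weight is $\epsilon(u)\prod u_i^{k_i}$. The operator $U_p$ commutes with tame translation. On an exponent $(\xi_i)$ of the normalised Jacquet module it has eigenvalue $\prod_i(p^{k_i-i}\xi_i(p))^{N+1-i}$. The limit $\eord=\lim U_p^{j!}$ exists on classical forms and on $p$-adic cusp forms. Let $\TT$ be the algebra of operators on ordinary $p$-adic cusp forms of a given tame level generated by the weight action and by the unramified operators $T_\ell$ giving the trace of the standard Satake parameter. Then $\TT$ is finite over the Iwasawa algebra of weights and acts on the ordinary cusp forms modulo every $\varpi^c$. It embeds in $\prod_y\ol\QQ_p$, where $y$ runs over the ordinary classical cusp eigenforms of level prime to $p$ whose weights are as regular as we wish.

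\item[(S3)] (\cite{Ar,CH,BC2}.) Each such $y$ has a representation $\rho_y:G_\QQ\to\mathrm O_{2N+1}(\ol\QQ_p)$, unramified away from $p$ and the level, with $\tr\rho_y(\mathrm{Fr}_\ell)=T_\ell(y)$. It has a $G_{\QQ_p}$-stable flag on whose graded pieces, starting from the subobject, inertia acts by $\cyc^{k_1-1},\dots,\cyc^{k_N-N},1,\cyc^{N-k_N},\dots,\cyc^{1-k_1}$.
\end{enumerate}

\section{The even symmetric powers of a modular form}\label{sec:sym}

Let $n\ge1$ and let $\Pi$ be a self-dual regular algebraic cuspidal representation of $\GL_{2n+1}(\mathbb A)$ with trivial central character. Let $V$ be its Galois representation, which is special orthogonal and satisfies $L(V,s)=L(s,\Pi)$. Let $\eta$ be a Dirichlet character and let $S$ be the set of primes at which $\Pi$ or $\eta$ ramifies. Fix a stable lattice $T\subset V\otimes\eta$ and put $\ol T=T/\varpi$ and $\ol T^*=\Hom(\ol T,\FF(1))$.

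\begin{hypothesis}\label{hyp}\mbox{}
\begin{enumerate}
\item We have $p>2n+3$, $p\notin S$, $\eta(p)=1$ and $\eta(-1)=(-1)^{n+1}$.
\item The restriction of $V$ to $G_{\QQ_p}$ has a stable flag with graded pieces $\delta_1,\dots,\delta_n,1,\delta_n^{-1},\dots,\delta_1^{-1}$, starting from the subobject. Here $\delta_i\cyc^{-h_i}$ is unramified, $h_1>\dots>h_n>0$, and $\ol\delta_i\ne1,\omega$.
\item The image of $G_\QQ$ in $\GL(\ol T)$ has a perfect normal subgroup $\mathfrak G$ that acts absolutely irreducibly and contains an element $\sigma_0$ whose characteristic polynomial has $1$ as a simple root.
\item For $\ell\in S$, the group $H^1(I_\ell,T)$ is torsion-free.
\end{enumerate}
\end{hypothesis}

\begin{proposition}\label{prop:sym}
If $f$ is a non-CM newform of weight $k\ge2$, then $V_{2n}$ comes from such a $\Pi$. Condition (3) holds if $p>2n+3$ and the residual image of $V_f$ contains $\mathrm{SL}_2(\FF_p)$. In the setting of Theorem~\ref{thm:intro}, all four conditions hold for all but finitely many of the primes considered.
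\end{proposition}
\begin{proof}
The first assertion is the main theorem of \cite{NT1}. By Dickson's classification, the residual image has a normal subgroup $\mathrm{SL}_2(\FF_{p^a})$. It is perfect and absolutely irreducible on $\Sym^{2n}$, and we take $\sigma_0=\operatorname{diag}(u,u^{-1})$ with $u$ generating $\FF_p^\times$. For an elliptic curve, (3) holds for large $p$ by Serre's open image theorem. We have $\ol\delta_{n+1-i}=(\omega\mu^{-2})^i$, where $\mu$ is unramified and sends an arithmetic Frobenius to $a_p(f)$, and this gives (2). For large $p$, inertia at $\ell\in S$ acts either through a group of order prime to $p$ or, up to a character of order prime to $p$, through a unipotent element that has a single Jordan block modulo $\varpi$. This gives (4).
\end{proof}

We assume Hypothesis~\ref{hyp} from now on. Let $T^+\subset T$ be the step of rank $n$ in the flag. Write $\delta_i(x)=x^{h_i}\xi_i(x)$ for $x\in\QQ_p^\times$. The Satake parameters of $\Pi_p$ are $1$ and the $\xi_i(p)^{\pm1}$. The number $\xi_i(p)$ has valuation $-h_i$, and it has complex absolute value $1$ by \cite{Cl}.

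\begin{lemma}\label{lem:pi}\mbox{}
\begin{enumerate}
\item Complex conjugation has $n$ eigenvalues $+1$ on $T$. For every finite order character $\theta$ of $\Gamma_Q$, the value $L(0,\Pi\times\eta\theta)$ is critical and non-zero.
\item There is a cuspidal representation $\pi$ of $G_n(\mathbb A)$, unramified outside $S$ and holomorphic of weight $k_i=h_i+i$, whose standard transfer is $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $V$, complex conjugation has determinant $1$ and trace $\pm1$ \cite{Ta}. This gives the eigenvalues and the criticality. The functional equation and the non-vanishing theorem of Jacquet--Shalika at $s=1$ give the rest of (1). The parameter $\Pi$ is simple, so every member of its packet occurs discretely \cite[Theorem 1.5.2]{Ar}. We choose the holomorphic discrete series at infinity. The resulting representation is cuspidal because it is tempered there.
\end{proof}

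\begin{definition}
A prime $q\notin S$ is \emph{auxiliary} if $q\equiv1\pmod p$, $\eta(q)=1$, and $1$ is a simple root of the characteristic polynomial of $\mathrm{Fr}_q$ on $\ol T$. We put $\cP_q=\det(1-[q]\mathrm{Fr}_q\mid T)$.
\end{definition}

Since $V$ is special orthogonal of odd dimension, $\mathrm{Fr}_q$ has the eigenvalue $1$ on $T$. Hence $\cP_q$ is a unit multiple of $1-[q]$. From now on, $Q$ consists of auxiliary primes.

\section{$p$-adic $L$-functions and Eisenstein series}\label{sec:an}

In this section $\theta\ne1$ is a finite order character of $\Gamma_Q$ and $\chi=\eta\theta$, so that $\chi^2\ne1$. A \emph{constant} is independent of $Q$ and $\theta$. Only finitely many constants occur, and we take $E$ to contain them.

\subsection{Some known facts on the doubling method}
Put $G=G_n$ and $G'=G_{n+1}$. Label the coordinates of $G_{2n+1}$ by $1,\dots,n,*,1',\dots,n'$ and let $\iota:G'\times G\to G_{2n+1}$ be the block embedding. Omitting $*$ gives $G\times G\to G_{2n}\subset G_{2n+1}$. For a symmetric matrix $\beta$, the part without the row and column $*$ is written
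$\beta^\flat=\left(\begin{smallmatrix}\beta_1&\beta_0\\{}^t\beta_0&\beta_2\end{smallmatrix}\right)$. If $\beta$ has rank $2n$ and $\det\beta^\flat\ne0$, let $\epsilon_\beta$ be the quadratic character attached to $(-1)^n\det\beta^\flat$. Let $J=\left(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right)$ and $\fd=w_{2n}n(J)$. For $\varphi$ in the complex conjugate $\ol\pi$, put $\varphi^\dagger(g)=\varphi(JgJ)$. These functions form a holomorphic representation $\pi'$.

For $N\in\{2n,2n+1\}$, let $I_N(\chi,s)$ be the space of sections with
\[f(n(b)m(a)g)=\chi(\det a)|\det a|^{s+N-n}f(g).\]
Let $\Eis(f)$ be the Siegel Eisenstein series. Locally, put $W_\beta(f)=\int f(w_Nn(b))\psi(-\tr\beta b)\,db$. If $f_p$ is supported on the big cell and $g_p\in P(\QQ_p)$, then for every $\beta$ the $\beta$th Fourier term of $\Eis(f)$ at $g$ is $\prod_vW_\beta(g_vf_v)$.

There are two $G_{2n}$-maps out of $I_{2n+1}(\chi,s)$ \cite{KR}. One is restriction, with values in $I_{2n}(\chi,s+1)$. The other is the operator $\cU$, with values in $I_{2n}(\chi,s)$, that integrates $f(w_{2n+1}n(b))$ over the row $*$ of $b$. It satisfies $W_{\beta^\flat\oplus0}(f)=W_{\beta^\flat}(\cU f)$. It is built from rank one intertwining operators for $\chi$ and $\chi^2$, so it is entire at a prime where $\chi^2$ ramifies.

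For $f\in I_{2n}(\chi,s)$ and $\varphi\in\ol\pi$, put $Z(f)\varphi=\int_Gf(\fd\,\iota(1,g))\,g\varphi\,dg$, locally or globally. The pullback formula \cite{GPR,Mo} evaluates
\begin{equation}\label{eq:pull}
\int_{G(\QQ)\backslash G(\mathbb A)}\Eis(f)(\iota(\,\cdot\,,g))\,\varphi(g)\,dg.
\end{equation}
For $N=2n$ it is $(Z(f)\varphi)^\dagger$. For $N=2n+1$ it is the Klingen Eisenstein series of the section
\[F(g')=\big(Z((g'f)|_{G_{2n}})\varphi\big)^\dagger\quad\text{of}\quad\operatorname{Ind}_{P'}^{G'}(\chi|\cdot|^s\otimes\pi'),\]
where $P'$ stabilises the line through the row vector $(0,\dots,0,1)$. We need four local facts.

\begin{enumerate}
\item[(D1)] At an unramified prime $\ell$, let $f^\circ$ be the spherical section with $f^\circ(1)=L_\ell(s+n,\chi)\prod_{j=0}^{n-1}L_\ell(2s+2j,\chi^2)$ if $N=2n$, and with $s+1$ in place of $s$ if $N=2n+1$. Restriction and $\cU$ both send $f^\circ$ to $f^\circ$. For $N=2n$, the operator $Z(f^\circ)$ acts on the spherical vector by $L_\ell(s,\Pi\times\chi)$. If $\beta$ has rank at least $2n$, then $W_\beta(f^\circ)$ is a polynomial in $\chi(\ell)\ell^{-s}$ over $\ZZ[1/\ell]$, equal to $1$ for almost all $\ell$, multiplied by $L_\ell(s,\epsilon_\beta\chi)$ when the rank is $2n$. See \cite{GPR,KR} and \cite[\S16]{Sh2}.

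\item[(D2)] Let $f_\infty^\circ$ be the section of scalar weight $n+1$ and let $\beta$ have rank at least $2n$. Its Whittaker function is holomorphic at $s=0$. If $\beta\ge0$, its value there corresponds to $e^{2\pi i\tr\beta Z}$ times a non-zero number depending only on $N$ and the rank. Otherwise the value is zero, except when $\beta$ has rank $2n$ and exactly one negative eigenvalue. Moreover, $\cU f^\circ_\infty$ is $f^\circ_\infty$ times a function holomorphic at $s=0$. See \cite{Sh1}.

\item[(D3)] Let $H(\beta^\flat)$ be the pluriharmonic projection of $\prod_{i=1}^n\det_i(\beta_0)^{k_i-k_{i+1}}$, where $k_{n+1}=n+1$ and $\det_i$ is the $i$th leading minor. Let $f_\infty$ be the image of $f^\circ_\infty$ under the corresponding raising operator. On restriction along $\iota$, this operator preserves holomorphy, multiplies $c(\beta)$ by $H(\beta^\flat)$, and produces the weights $(k_1,\dots,k_n)$ on $G$ and $(k_1,\dots,k_{n+1})$ on $G'$ \cite{Ib}. Let $\varphi_\infty$ be the conjugate of the highest weight vector of the lowest $K$-type. For $N=2n$ and $s\in\{0,1\}$, the vector $Z(f_\infty)\varphi_\infty$ is a finite non-zero multiple of $\varphi_\infty$; see \cite{Liu2} and \cite[\S2.7]{LiR}.

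\item[(D4)] At $\ell\in S$, a normalised intertwining operator $I_{2n}(\chi^{-1},1-s)\to I_{2n}(\chi,s)$ multiplies $Z$ by $\gamma(s,\Pi_\ell\times\chi)^{-1}$ and $W_\beta$ by $\gamma(s,\epsilon_\beta\chi)^{-1}$, up to roots of unity of bounded order and monomials in $\ell^{1/2}$ and $\theta(\ell)\ell^{-s}$ \cite{LR,Ik}. (The doubling $\gamma$-factors of $\pi_\ell$ are those of $\Pi_\ell$, by the global functional equations and stability \cite{RS}.)
\end{enumerate}

\subsection{The choice of sections}
Fix a factorisable vector $\varphi^p$ of $\ol\pi$ away from $p$, spherical outside $S$ and with $\varphi_\infty$ as in (D3). We use $f_\infty$ at infinity and $f^\circ$ outside $S\cup Q\cup\{p\}$.

For $\ell\in S$, fix a small principal congruence subgroup $K_\ell\subset G_N(\ZZ_\ell)$. Let $f_\ell$ be supported on $P\fd K_\ell$ and equal to $1$ on $\fd K_\ell$. For $N=2n$, the vector $Z(f_\ell)\varphi_\ell$ is a non-zero constant multiple of $\varphi_\ell$, and we modify the section to restore the Euler factor. The Laurent polynomials $L_\ell(s,\Pi\times\chi)^{-1}$ and $L_\ell(1-s,\Pi\times\chi^{-1})^{-1}$ in $\theta(\ell)\ell^{-s}$ are coprime, because $\Pi_\ell$ is unitary and generic. By (D4), a fixed polynomial combination $f_\ell^\sharp$ of $f_\ell$ and of the intertwined section satisfies
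\[Z(f^\sharp_\ell)\varphi_\ell=L_\ell(s,\Pi\times\chi)\varphi_\ell.\]
Also by (D4), $W_\beta(f_\ell^\sharp)/L_\ell(s,\epsilon_\beta\chi)$ is a Laurent polynomial whose coefficients are bounded independently of $\beta$. We use $f_\ell^\sharp$ for $N=2n$ and $f_\ell$ for $N=2n+1$.

For $q\in Q$, take the analogue of $f_\ell$ for the principal congruence subgroup of level $q$, and let $f_q$ be the sum of its translates under $\iota(1,G(\FF_q))$. It is fixed by $\iota(1,G(\ZZ_q))$. For $N=2n$ we have $Z(f_q)\varphi_q=\varphi_q$. For $N=2n+1$, the section $F_q$ is supported on $P'$ times the principal congruence subgroup of level $q$, and equals $\varphi_q^\dagger$ on that subgroup.

At $p$, let $f_p$ be the section supported on the big cell with
\begin{equation}\label{eq:fp}
W_\beta(f_p)=\begin{cases}\theta_p(\det2\beta_0)&\text{if $\beta$ is integral, $\beta_0\in\GL_n(\ZZ_p)$ and $\beta_2\equiv0\pmod p$,}\\0&\text{otherwise.}\end{cases}
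\end{equation}
Then $\cU f_p=f_p$. For $\beta$ in the support, $\beta^\flat$ is invertible over $\ZZ_p$, and $\epsilon_\beta(p)=1$ if the rank is $2n$.

Let $\sigma$ be the irreducible representation of $\GL_n(\QQ_p)$ induced from $\xi_1,\dots,\xi_n$. It is a direct summand of the normalised Jacquet module of $\pi_p$ along $P$. Let $\varphi_p$ be the functional on $\pi_p$ given by the spherical functional on $\sigma$. We treat it as a generalised vector of $\ol\pi_p$; in any integral it can be replaced by its average over a small open subgroup. Its average $\varphi_p^1$ over the integral $\bar n(b)$ is Casselman's canonical lift of the spherical vector of $\sigma^\vee$. Put
\[\varphi=\varphi^p\otimes\varphi_p,\qquad\varphi'=(\varphi^p\otimes\varphi^1_p)^\dagger\in\pi'.\]
The vector $\varphi'_p$ maps to a non-zero spherical vector of $\sigma$ in the Jacquet module of $\pi'_p$.

\begin{lemma}\label{lem:zp}
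For $N=2n$ we have, up to a non-zero constant, $Z(f_p)\varphi_p=\prod_{i=1}^n\gamma(s,\xi_i\theta_p)^{-1}\varphi_p^1$.
\end{lemma}
\begin{proof}
Write $f_p(w_{2n}n(b))=\alpha_1(b_1)\alpha_0(b_0)\alpha_2(b_2)$. The element $\fd\iota(1,g)$ lies in the big cell exactly when $g=\bar n(-b_1)m({}^tb_0^{-1})n(b_2)$, and then
\[f_p(\fd\iota(1,g))=\theta_p(\det b_0)|\det b_0|^{s+n}\alpha_1(b_1)\alpha_0(b_0)\alpha_2(b_2),\qquad dg=|\det b_0|^{-n-1}db_1\,d^\times b_0\,db_2.\]
The integral over $b_2$ is $1$, since $n(b_2)$ fixes $\varphi_p$. The integral over $b_1$ is the average defining $\varphi_p^1$. The Jacquet module contributes a factor $|\det b_0|^{(n+1)/2}$, so the integral over $b_0$ is the Godement--Jacquet integral of $\sigma\otimes\theta_p$ at $s$. By \eqref{eq:fp}, the other side of its functional equation is the integral of a constant over $\GL_n(\ZZ_p)$.
\end{proof}

\begin{lemma}\label{lem:lambda}
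There are finitely many constants $b_i$ and matrices $\beta^{(i)}$ with the following property. Let $\Psi$ be a holomorphic form on $G$ of weight $(k_1,\dots,k_n)$, with the fixed level at $S$, level $\Gamma_0(p^r)$ at $p$ for some $r$, and full level elsewhere. Then
\[\int_{G(\QQ)\backslash G(\mathbb A)}\Psi\varphi=\lim_{j\to\infty}\sum_ib_i\,c(p^{2\cdot j!}\beta^{(i)};\Psi).\]
\end{lemma}
\begin{proof}
For $r=1$ the space is finite-dimensional, so the integral is a finite combination $\sum b_ic(\beta^{(i)};\Psi)$. Let $U$ be the normalised Hecke operator of $m(p1_n)$. For large $j$, the form $U^{j!}\Psi$ has level $\Gamma_0(p)$ and coefficients $c(p^{2\cdot j!}\beta;\Psi)$. By the definition of $\varphi_p$, applying $U$ multiplies the integral by the unit $\prod_ip^{h_i}\xi_i(p)$, whose $j!$th power tends to $1$.
\end{proof}

Let $\Lambda'_Q$ be obtained from $\Lambda_Q$ by adjoining all roots of unity of order prime to $p$ and completing.

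\begin{lemma}\label{lem:int}
For both values of $N$, the series $\Eis(f)$ is regular at $s=0$, and \eqref{eq:pull} is then a holomorphic form. After multiplication by a non-zero constant, each of its Fourier coefficients is the value at $\theta$ of an element of $\Lambda'_Q$.
\end{lemma}
\begin{proof}
Start with $f_\infty^\circ$ at infinity. The sections $f_\ell$ and $f_q$ are sums of translates of big cell sections for which $W_\beta$ is $0$ or a power of the prime. By (S1) we may replace them by such sections. By (D1) and \eqref{eq:fp}, the finite part of the $\beta$th Fourier term at $s=0$ is then the value at $\theta$ of a uniformly bounded element of $\Lambda_Q[1/p]$, multiplied by $L^{pQ}(0,\epsilon_\beta\chi)$ if $\beta$ has rank $2n$.

If $\beta$ has rank $2n$ and one negative eigenvalue, then $\epsilon_\beta\chi$ is even and non-trivial, so this $L$-value is zero. With (D2), this shows that the series is regular at $s=0$ and holomorphic. If $\beta\ge0$, then $\epsilon_\beta\eta$ is odd and unramified at $p$, so the $L$-values are interpolated by an integral Stickelberger element. Now apply (D3) and Lemma~\ref{lem:lambda}. The constants in that lemma do not depend on $Q$, because $f_q$ is fixed by $\iota(1,G(\ZZ_q))$. For fixed $Q$ all coefficients lie in a finite extension of $E$, so the limit exists by compactness.
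\end{proof}

\subsection{The $p$-adic $L$-functions}
Let $g_Q=\prod_{q\in Q}\big(-\sum_{u\in\FF_q^\times}\langle u\rangle\zeta_q^u\big)^n$, where $\langle u\rangle$ is the image of $u$ in $\Delta_q$. Each factor has augmentation $1$, so $g_Q$ is a unit of $\Lambda_Q'$.

\begin{theorem}\label{thm:L}
There is $\Omega\in\mathbb C^\times$ such that for every $Q$ there is a unique $L_Q\in\Lambda_Q$ with
\[\theta(L_Q)=\theta(g_Q)\prod_{i=1}^n\gamma(0,\xi_i\theta_p)^{-1}\cdot\frac{L^{pQ}(0,\Pi\times\eta\theta)}{\Omega}\]
for all finite order $\theta\ne1$. These elements have the following properties.
\begin{enumerate}
\item The image of $L_{Q\cup\{q\}}$ in $\Lambda_Q$ is $\cP_qL_Q$.
\item We have $L_Q\equiv(1-[p])L_Q^\imp\pmod X$ for some $L_Q^\imp\in E[\Delta_Q]$, bounded independently of $Q$, whose value at a character $\theta\neq1$ of $\Delta_Q$ is
\[\theta(g_Q)\prod_{i=1}^n\Big(1-\frac{\theta([p])}{\xi_i(p)}\Big)\Big(1-\frac1{p\,\theta([p])\xi_i(p)}\Big)\cdot\frac{L^Q(0,\Pi\times\eta\theta)}{\Omega}.\]
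\end{enumerate}
\end{theorem}
\begin{proof}
For $N=2n$ and $s=0$, the local computations show that \eqref{eq:pull} is a non-zero constant times
\[\prod_i\gamma(0,\xi_i\theta_p)^{-1}L^{pQ}(0,\Pi\times\chi)\,\varphi'.\]
Take a Fourier coefficient that is non-zero on $\varphi'$, apply Lemma~\ref{lem:int}, and multiply by $g_Q$. This gives $L_Q\in\Lambda'_Q$. In the coordinates of the proof of Lemma~\ref{lem:zp} we see that $f_q(w_{2n}n(ub))=\theta_q(u)^{-n}f_q(w_{2n}n(b))$ for $u\in\ZZ_q^\times$. Hence the automorphism $\zeta\mapsto\zeta^u$ of the $q$-power roots of unity multiplies $W_\beta(f_q)$ by $\langle u\rangle^n$ and $g_Q$ by $\langle u\rangle^{-n}$. So $L_Q\in\Lambda_Q$. Part (1) follows from the interpolation formula.

If $\theta$ is unramified at $p$, every Fourier term of $\Eis(f)$ contains the Euler factor $1-\theta([p])p^{-s}$, since $\epsilon_\beta(p)=1$. The proof of Lemma~\ref{lem:int} applies to the quotient of $\Eis(f)$ by this factor, with $L^Q(0,\epsilon_\beta\chi)$ in place of $L^{pQ}(0,\epsilon_\beta\chi)$. We obtain $L_Q^\imp$ in the same way, taking the limit of Lemma~\ref{lem:lambda} along a subsequence.
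\end{proof}

\begin{definition}
A period $\Omega$ is \emph{admissible} if $L_Q\in\Lambda_Q$ for all $Q$. We fix any admissible period and call $L_p(V,\eta)=L_\emptyset\in\Lambda$ the $p$-adic $L$-function.
\end{definition}

It is non-zero by Lemma~\ref{lem:pi}, and it has a trivial zero at $X=0$. The factor at $p$ is the one predicted by Coates and Perrin-Riou; compare \cite{LiR}.

\subsection{The Klingen family}
Let $\cE_Q$ be the $p$-adic form on $G'$ with coefficients in $\Lambda_Q'$ given by Lemma~\ref{lem:int} for $N=2n+1$. Up to a non-zero constant, $\theta(\cE_Q)$ is $L^{pSQ}(1,\Pi\times\chi)$ times the Klingen series whose section is $F_v$ at $v\in S\cup Q\cup\{p,\infty\}$ and is the standard spherical section elsewhere.

\begin{proposition}\label{prop:kl}\mbox{}
\begin{enumerate}
\item The form $\theta(\cE_Q)$ has $p$-adic weight $\theta_p(u_{n+1})^{-1}\prod_{i=1}^{n+1}u_i^{k_i}$. The operator $T_\ell$ acts on it by the trace of $\mathrm{Fr}_\ell$ on $\chi^{-1}\oplus V\oplus\chi$.
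\item There is a non-zero $D\in\Lambda$, independent of $Q$, with the following property. If $[\ell]\in\Gamma$ for all $\ell\in S$, then $D\prod_{q\in Q}(\tau_q-1)$ times any singular Fourier coefficient of any tame translate of $\cE_Q$ lies in $L_Q\Lambda'_Q$.
\item Let $q_0\in Q$ and let $\theta_0\ne1$ be a character of $\Delta_{q_0}$. Then $\eord\theta_0(\cE_{\{q_0\}})\ne0$. Moreover, a sum of tame translates of $\theta_0(\cE_Q)$ equals
$\prod_{q\in Q\smallsetminus\{q_0\}}L_q(1,\Pi\times\eta\theta_0)^{-1}\theta_0(\cE_{\{q_0\}})$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We have $W_\beta(m(a)f_p)=\theta_p(\det a)^{-1}W_{{}^ta\beta a}(f_p)$ for $a\in\GL_{2n+1}(\ZZ_p)$. With \eqref{eq:fp}, this gives the unipotent invariance and the weight. The eigenvalues are those of the induced representation.

(2) Suppose that $\beta\ge0$ contributes to a singular coefficient on $G'$. Then $\beta$ kills a primitive vector supported in the coordinates $1,\dots,n,*$. Its coordinate $*$ is a $p$-adic unit, because $\beta_0$ is invertible modulo $p$. Applying $m(a)$ with $a$ upper unipotent over $\ZZ_{(p)}$ only changes the tame translate. We may therefore assume that $\beta=\beta^\flat\oplus0$.

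For the translate by $g'$, these terms add up to the series $\Eis(\cU(g'f))$ on $G_{2n}$. By \eqref{eq:pull}, the coefficients in question are Fourier coefficients of $(Z(\cU(g'f))\varphi)^\dagger$. An element of $P'(\mathbb A^{p,\infty})$ changes this form by a tame translation and a unit of $\Lambda_Q$, so we may assume that $g'$ is integral. The form is then a constant times $\theta(g_Q^{-1}L_Q)$ times the vector obtained from $\varphi'$ by the substitutions
\[\varphi_\ell\mapsto L_\ell(s,\Pi\times\chi)^{-1}Z(\cU(g'_\ell f_\ell))\varphi_\ell\quad(\ell\in S),\qquad\varphi_q\mapsto Z(\cU(g'_qf_q))\varphi_q\quad(q\in Q).\]
For $\ell\in S$ only finitely many vectors arise. Each is a rational function of $\theta([\ell])\ell^{-s}$ with values in a fixed finite-dimensional space. We clear their denominators with a polynomial in $[\ell]$. This is non-zero in $\Lambda$, and $D$ is a constant times the product of these polynomials.

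It is enough to consider $\theta$ ramified at $p$ and at every $q\in Q$, thanks to the factors $\tau_q-1$. On $G_{2n}(\ZZ_q)$, the integral defining $\cU(g'_qf_q)$ is a power series in $\theta([q])q^{-s}$ with coefficients in $\ZZ[1/q][\Delta_q]$. It is entire when $\theta_q$ is ramified, so we may truncate it at a degree independent of $\theta$. This section is fixed by $\iota(1,G(\ZZ_q))$. A Lagrangian outside the open $G\times G$-orbit meets the second factor, so it is fixed by elements of $\iota(1,G(\ZZ_q))$ that act on it with any given unit determinant. The section therefore vanishes there, and so has compact support in the open orbit. Hence $Z(\cU(g_q'f_q))\varphi_q$ is the value at $\theta$ of a finite $\Lambda_Q$-linear combination of translates of $\varphi_q$. By (S1), the tame translates of $\varphi'$ have uniformly bounded coefficients, and (2) follows.

(3) If $\theta_0$ is unramified at $q$, the translates of $F_q$ indexed by the lines in $\FF_q^{2n+2}$ add up to the spherical section. This gives the second assertion.

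For the first, note that $L(1,\Pi\times\chi)\ne0$. Also, formation of the Klingen series is injective at $s=0$: it is regular on the unitary axis, and the two parts of its constant term transform by the distinct characters $\chi^{\pm1}$. We have $F_v\ne0$ for $v\ne p$, using (D3) at infinity. By (S2), it remains to show that $F_p$ has a non-zero component at the exponent $(\xi_1,\dots,\xi_n,\chi_p^{-1})$ of the Jacquet module for the Borel subgroup.

As $f_p$ is supported on the big cell, $F_p$ vanishes on the closed set $P'P$. Let $w_*$ be the Weyl element in the coordinate $*$, and let $b$ run over the symmetric matrices supported in the row and column $*$. The cosets $P'w_*n(b)$ form a Borel orbit that is closed in the complement of $P'P$. Since $w_{2n+1}=w_{2n}w_*$, Lemma~\ref{lem:zp} at $s=1$ shows that $F_p(w_*n(b))$ is zero unless $b$ is integral, and is then a non-zero constant times $\prod_i\gamma(1,\xi_i\chi_p)^{-1}\varphi'_p$. These $\gamma$-factors are finite and non-zero. Integrate over $b$, project to $\sigma$, and evaluate at the identity. On sections vanishing on $P'P$, this is a functional on the Jacquet module with the required exponent, and it does not kill $F_p$. We conclude by exactness of the Jacquet functor.
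\end{proof}

\section{Selmer groups and the Main Conjecture}\label{sec:alg}

\subsection{Selmer groups}
Let $A^*=\Hom(T,\mu_{p^\infty})$. Let $\Sel(\QQ_\infty,A^*)$ be the group of classes in $H^1(\QQ_\infty,A^*)$ that are locally trivial away from $p$ and die in $H^1(\QQ_{\infty,p},\Hom(T^+,\mu_{p^\infty}))$. The group $\Gamma$ acts on its Pontryagin dual by $(\gamma\phi)(x)=\phi(\gamma x)$.

Let $\mathbf T=T\otimes\Lambda_Q$, where $G_\QQ$ acts on $\Lambda_Q$ through $G_\QQ\to\Gamma_Q$. Put
\[C_p=R\Gamma(\QQ_p,(T/T^+)\otimes\Lambda_Q),\qquad C_q=R\Gamma(\QQ_q,\mathbf T),\qquad C_\ell=R\Gamma(\FF_\ell,H^1(I_\ell,\mathbf T))[-1]\]
for $q\in Q$ and $\ell\in S$. The Selmer complex \cite{Ne} is
\[\cC_Q=\operatorname{Cone}\Big(R\Gamma(\ZZ[1/pSQ],\mathbf T)\to\bigoplus_{v\in S\cup Q\cup\{p\}}C_v\Big)[-1].\]

\begin{lemma}\label{lem:complex}
The complex $\cC_Q$ is represented by a square matrix over $\Lambda_Q$, placed in degrees $1$ and $2$. Let $a_Q$ be its determinant. Then the image of $a_{Q\cup\{q\}}$ in $\Lambda_Q$ is $\cP_qa_Q$ up to a unit, and $H^2(\cC_\emptyset)\cong\Sel(\QQ_\infty,A^*)^\vee$.
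\end{lemma}
\begin{proof}
By Hypothesis~\ref{hyp}(4), the complex is perfect and commutes with base change. Its Euler characteristic is zero by Lemma~\ref{lem:pi}. Its reduction modulo the maximal ideal has no $H^0$ or $H^3$, since $\ol T$ and $\ol T^*$ have no invariants. This gives the matrix. The formula for the determinant follows from the exact triangle
\[\cC_{Q\cup\{q\}}\otimes\Lambda_Q\to\cC_Q\to R\Gamma(\FF_q,\mathbf T).\]
The last assertion is Poitou--Tate duality. There is no extra term at $p$, because $\ol\delta_i\ne\omega$ implies $H^0(\QQ_{\infty,p},\Hom(T^+,\mu_{p^\infty}))=0$.
\end{proof}

\subsection{The Main Conjecture}
The following is due to Coates--Schmidt \cite{CS} for the symmetric square and to Greenberg \cite{Gr} in general.

\begin{conjecture}
The module $\Sel(\QQ_\infty,A^*)^\vee$ is $\Lambda$-torsion, and $L_p(V,\eta)$ generates its characteristic ideal in $\Lambda[1/p]$.
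\end{conjecture}

Our main result is the following. With Proposition~\ref{prop:sym}, it implies Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp}. Then $\Sel(\QQ_\infty,A^*)^\vee$ is $\Lambda$-torsion and, for every admissible period,
\[L_p(V,\eta)\in\Char_\Lambda\big(\Sel(\QQ_\infty,A^*)^\vee\big).\]
\end{theorem}

\begin{remark}
The divisibility holds in $\Lambda$ itself, in particular for the optimal period, for which the $L_Q$ are integral and not all divisible by $\varpi$. We do not compare that period with a motivic one.
\end{remark}

The proof is completed in Section~\ref{sec:exc}.

\subsection{The choice of auxiliary primes}

\begin{lemma}\label{lem:cheb}
Fix $Q$ and $M\ge1$, and finite linearly independent subsets of $H^1(\QQ,\ol T)$ and of $H^1(\QQ,\ol T^*)$. There is an auxiliary prime $q\notin Q$, with $\Delta_q=\langle\tau_q\rangle$ of order $p^M$, at which all these classes are unramified and non-zero. We may also prescribe the image of $[q]$ in $\Delta_Q$ and, as powers of $\tau_q$, the images in $\Delta_q$ of the $[v]$ for $v\in S\cup Q\cup\{p\}$.
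\end{lemma}
\begin{proof}
Let $K_1$ be generated by $\mu_{p^M}$, the fields cut out by $\eta$ and $\Delta_Q$, and the $p^M$th roots of these primes $v$. The three abelian fields have disjoint ramification. The primes $v$ stay independent modulo $p$th powers in any abelian field, since $p$ is odd. So the conditions $q\equiv1\pmod{p^M}$ and $\eta(q)=1$, together with the prescriptions, are satisfied when $\mathrm{Fr}_q$ is a suitable element of $\Gal(K_1/\QQ)$.

Let $K=K_1\QQ(\ol T)$. As $K_1/\QQ$ is solvable and $\mathfrak G$ is perfect, $\mathfrak G$ is a normal subgroup of $\Gal(K/\QQ)$ that fixes $K_1$. We claim that $\Gal(K/\QQ)$ has an element $g$ that meets the conditions on $K_1$ and acts as $\sigma_0$ on $\ol T$. Let $K_2$ be generated by $\QQ(\ol T)$, $\mu_{p^M}$ and the field of $\eta$. It is unramified at $Q$. It contains no non-trivial Kummer extension generated by a $p$th root of a rational number, by the following argument. Such an extension would produce a composition factor $\ZZ/p$ in the image of $G_\QQ$ in $\GL(\ol T)$. But an irreducible linear group in dimension at most $p-3$ has no such factor \cite[Theorem B]{Gu}. So the element $\sigma_0\in\mathfrak G\subset\Gal(K_2/\QQ)$ extends to an element $g$ as claimed.

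We have $H^1(\mathfrak G,\ol T)=H^1(\mathfrak G,\ol T^*)=0$ by \cite[Theorem A]{Gu}, since $2n+1\le p-3$. Hence restriction to $G_K$ is injective on both cohomology groups. The absolutely irreducible modules $\ol T$ and $\ol T^*$ are not isomorphic, as their determinants differ on inertia at $p$. Therefore the joint values of our cocycles on $G_K$ span the full sum of copies of $\ol T$ and $\ol T^*$. Reducing modulo the image of $g-1$, we get homomorphisms $G_K\to\FF$, one for each class, that are linearly independent over $\FF$. By multilinearity of a non-zero minor, we can compose each with an $\FF_p$-linear form on $\FF$ so that they stay independent. Their values can then be prescribed freely. So there is $h\in G_K$ such that every cocycle is non-zero at $gh$ modulo the image of $g-1$. Now apply Chebotarev's theorem.
\end{proof}

For $Q=\{q_0,\dots,q_r\}$ write $\tau_i=\tau_{q_i}=1+t_i$. An element of the maximal ideal $\mathfrak m$ of $\Lambda_Q$ has a \emph{linear part} in $\mathfrak m/(\varpi,\mathfrak m^2)$, which is a linear form over $\FF$ in $X,t_0,\dots,t_r$.

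\begin{proposition}\label{prop:irr}
Let $j>b\ge1$. There is an auxiliary prime $q_0$ with $\#\Delta_{q_0}=p^j$ that has the following property. For each $M\ge2$ there are auxiliary primes $q_1,\dots,q_r$ with $\#\Delta_{q_i}=p^M$, where $r\geq4$ is bounded independently of $M$, such that for $Q=\{q_0,\dots,q_r\}$ the following hold.
\begin{enumerate}
\item In $\Delta_Q$ we have $[\ell]=1$ for $\ell\in S$, and
\[[p]=[q_0]=\tau_r,\qquad[q_i]=\tau_0^{p^b}\tau_r\quad(0<i<r),\qquad[q_r]=\tau_0^{p^b}\tau_1\tau_2\tau_3.\]
\item The complex $\cC_Q$ is represented by a matrix of size $r+2$ with entries in $\mathfrak m$. The determinant $\Phi$ of its linear part is irreducible in $\FF[X,t_0,\dots,t_r]$ and has degree one in $X$.
\end{enumerate}
\end{proposition}
\begin{proof}
We choose the primes one at a time using Lemma~\ref{lem:cheb}, with the prescriptions needed for (1).

For auxiliary $v$, let $H_v=H^1(\QQ_v,\ol T)\cong H^1(\QQ_v,\FF)$. Let $H_p=H^1(\QQ_p,\FF)$, which embeds in $H^1(\QQ_p,\ol T/\ol T^+)$ because $\ol\delta_i\ne1$. Each $H_v$ is a plane of homomorphisms $\QQ_v^\times\to\FF$. Let $x_v$ be evaluation at $v$, and let $y_v$ be evaluation at a unit representing $\tau_v$, or at $1+p$ if $v=p$. Let $\mathcal W(Q)$ be the space of classes in $H^1(\QQ,\ol T)$ that are unramified outside $Q\cup\{p\}$ and map into $H_p$ at $p$.

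\emph{Step 1.} Consider the Selmer group in $\mathcal W(Q)$ cut out by $x_v=0$ for all $v\in Q\cup\{p\}$. By the Greenberg--Wiles formula, it has the same dimension as its dual Selmer group. (The condition at $p$ has dimension $n+\dim H^0(\QQ_p,\ol T)$, by Hypothesis~\ref{hyp}(2).) If both groups are non-zero, add a prime $q$ at which one class from each is non-zero. By global reciprocity, a class in the new Selmer group is unramified at $q$, and hence is zero there. So the dimension drops. Starting from $q_0,\dots,q_3$, we reach after boundedly many steps a set $Q'=\{q_0,\dots,q_{r-1}\}$ for which both groups vanish.

\emph{Step 2.} Put $\Sigma'=Q'\cup\{p\}$. By the same formula, $\mathcal W(Q')$ has a basis $(w_v)_{v\in\Sigma'}$ dual to the $x_v$. For each $v\in\Sigma'$ there is also a class $w'_v\in H^1(\QQ,\ol T^*)$ that pairs non-trivially with the line $x_v=0$ and satisfies all the other dual conditions. Choose $q=q_r$ so that all $w_v$ and $w'_v$ are non-zero at $q$. Put $Q=Q'\cup\{q\}$ and $\Sigma=\Sigma'\cup\{q\}$. Then $\mathcal W(Q)=\mathcal W(Q')\oplus\FF w_q$, where $y_q(w_q)=1$ and $x_v(w_q)=0$ for $v\in\Sigma'$. The choice of $q$ and reciprocity between $w_q$ and $w'_v$ give
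\begin{equation}\label{eq:link}
x_q(w_v)\ne0\quad\text{and}\quad y_v(w_q)\ne0\qquad(v\in\Sigma').
\end{equation}

\emph{Step 3.} The space $\mathcal W(Q)$ has dimension $r+2$ and embeds in $\bigoplus_{v\in\Sigma}H_v$. The long exact sequence of the cone and the Euler characteristic therefore give
\[H^1(\cC_Q\otimes\FF)=\bigoplus_{v\in\Sigma}H^0(\QQ_v,\FF),\qquad H^2(\cC_Q\otimes\FF)=\Big(\bigoplus_{v\in\Sigma}H_v\Big)\Big/\mathcal W(Q).\]
So a minimal matrix has size $r+2$. Its linear part is the Bockstein map, which is the cup product with the universal homomorphism $\Gamma_Q\to\mathfrak m/(\varpi,\mathfrak m^2)$. Up to sign, it sends the $v$th basis vector to the element of $H_v$ with $(x_v,y_v)=(s_v,t_v)$. Here $t_p=X$, $t_{q_i}=t_i$, and $s_v$ is the linear part of $[v]-1$. By (1), $s_v=t_r$ for $v\in\Sigma'$ and $s_q=t_1+t_2+t_3$. Hence, up to a non-zero scalar,
\[\Phi=\det\big(x_v(w_{v'})t_v-y_v(w_{v'})s_v\big)_{v,v'\in\Sigma}=\det(\mathsf D+t_r\mathsf N).\]
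The matrix $\mathsf D$ is diagonal, with entries $t_v$ for $v\in\Sigma'$ and $-s_q$. The matrix $\mathsf N$ has entries in $\FF$, and $\mathsf N_{vq}\mathsf N_{qv}\ne0$ for $v\in\Sigma'$ by \eqref{eq:link}. In particular, $\Phi$ has degree one in $X$.

\emph{Step 4.} Modulo $t_r$, the form $\Phi$ is a product of distinct linear forms. If $\Phi=\Phi_1\Phi_2$ non-trivially, we may assume that, modulo $t_r$, $s_q$ divides $\Phi_1$ and some $t_v$ with $v\in\Sigma'$ divides $\Phi_2$. Both factors then lie in the prime ideal $(t_r,t_v,s_q)$. The other diagonal entries are units at this prime. So the initial form of $\Phi$ there is a unit times
\[(t_v+\mathsf N_{vv}t_r)(-s_q+\mathsf N_{qq}t_r)-\mathsf N_{vq}\mathsf N_{qv}t_r^2.\]
This quadratic form has rank three, so it is irreducible. This is a contradiction.
\end{proof}

\section{Exceptional zeros and the divisibility}\label{sec:exc}

\subsection{Passage to the limit}
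Fix $b\ge1$ so large that $\zeta_{p^{b+1}}-1$ has smaller valuation than $\varpi$, and let $j>b$. Take $q_0$ and the sets $Q=Q_M$ from Proposition~\ref{prop:irr}. Lift $L_{Q_M}$, $L^\imp_{Q_M}$ and the matrix of $\cC_{Q_M}$ to power series in $X,t_1,\dots,t_r$ over $E[\Delta_{q_0}]$, keeping the same bounds. By compactness, we can pass to a subsequence of the $M$ on which $r$ and $\Phi$ are constant and these lifts converge. We obtain
\[a_\infty,\,L_\infty\in\OO[\Delta_{q_0}][[X,t_1,\dots,t_r]]\]
and a bounded series $L_\infty^\imp$. By Theorem~\ref{thm:L} and Lemma~\ref{lem:complex}, we have up to units
\begin{equation}\label{eq:axis}
a_\infty(X,0)=(1-\tau_0^{p^b})^ra_{\{q_0\}},\qquad L_\infty(X,0)=(1-\tau_0^{p^b})^rL_{\{q_0\}}.
\end{equation}

Until Section~\ref{sec:end}, fix a character $\theta_0$ of $\Delta_{q_0}$ of order greater than $p^b$. Let $\OO'$ be the ring of integers of the field $E'$ generated by its values. We specialise at $\theta_0$ and regard $a_\infty$ and $L_\infty$ as elements of $R=\OO'[[X,t_1,\dots,t_r]]$. The purpose of $\theta_0$ is to keep the Euler factors at $q_1,\dots,q_r$ from vanishing at the origin.

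\begin{lemma}\label{lem:prime}
The element $a_\infty$ is prime in $R$.
\end{lemma}
\begin{proof}
Filter $R$ by the valuation for which $X$, the $t_i$ and $\theta_0(\tau_0)-1$ have value $1$. Then $\varpi$ has value greater than $1$. The graded ring is a polynomial ring that is finite free over $\FF[X,t_0,\dots,t_r]$, and the initial form of $a_\infty$ is $\Phi$. By Proposition~\ref{prop:irr}, $\Phi$ is linear in $X$ with coprime coefficients. They remain coprime after this flat extension. So the initial form is irreducible, and hence so is $a_\infty$. The ring $R$ is factorial.
\end{proof}

\subsection{Eisenstein congruences near the trivial zero}

\begin{proposition}\label{prop:ribet}
Let $x\in(\OO')^{r+1}$ be sufficiently close to the origin, with all coordinates non-zero. If $L_\infty(x)=0$, then $a_\infty(x)=0$.
\end{proposition}
\begin{proof}
\emph{Step 1: cusp forms.} The pair $(\theta_0,x)$ defines a homomorphism $\Lambda_{Q_M}\to\OO'/\varpi^M$, and so a character $\theta_M$ of $G_\QQ$. By assumption $\theta_M(L_{Q_M})$ tends to $0$. The value of $D\prod_q(\tau_q-1)$ at $(\theta_0,x)$ is non-zero and independent of $M$. By Proposition~\ref{prop:kl}(2), the form $\theta_M(\cE_{Q_M})$ is cuspidal modulo a power of $\varpi$ that tends to infinity.

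The Euler factors in Proposition~\ref{prop:kl}(3) have bounded valuation, since $\theta_0(\tau_0)^{p^b}\ne1$. So there is $c$, independent of $M$ and $x$, such that $\eord\theta_0(\cE_{Q_M})\not\equiv0\pmod{\varpi^c}$ for large $M$. If $x\equiv0\pmod{\varpi^c}$, the same holds for $\eord\theta_M(\cE_{Q_M})$. We obtain local components $\TT_M$ of the algebras in (S2), and homomorphisms
\[\TT_M\to\OO'/\varpi^{m_M},\qquad m_M\to\infty,\]
that give the weight and the eigenvalues in Proposition~\ref{prop:kl}(1).

\emph{Step 2: uniform finiteness.} Let $y$ run over the very regular classical points of $\TT_M$, and let $\cA_M$ be the image of $\TT_M[G_\QQ]$ under $\prod_y\rho_y$. By Chebotarev's theorem its trace takes values in $\TT_M$. The algebra $\cA_M$ is finite over $\TT_M$, because the trace pairing is non-degenerate and $\TT_M$ is reduced and noetherian.

We claim that it is spanned by a bounded number of elements of $G_\QQ$. Reduce modulo the maximal ideal of $\TT_M$ and let $\mathcal J$ be the kernel of the trace pairing. The Cayley--Hamilton identity and the Nagata--Higman theorem bound the nilpotence order of $\mathcal J$, since $p>2n+3$ \cite[\S1.2]{BC1}. The absolute Galois group of the fixed number field cut out by $\ol T$ and $\eta$ maps to the $p$-group $1+\mathcal J$. This map is ramified at boundedly many primes, so by class field theory its image has boundedly many generators. The claim follows from Nakayama's lemma.

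\emph{Step 3: an extension.} Fix a non-principal ultrafilter on the set of $M$. Let $\TT^*$, $\cA^*$ and $G^*$ be the ultraproducts of the $\TT_M$, the $\cA_M$ and $G_\QQ$. Taking limits gives a homomorphism $\TT^*\to\OO'$, a character $\chi=\lim\eta\theta_M$ of $G^*$, and an action of $G^*$ on $V$, whose scalars we extend to $E'$. Let $\TT$ and $\cA$ be the localisations at the kernel of $\TT^*\to\OO'$. By Step 2, $\cA$ is finite over the local ring $\TT$ and is spanned by $G^*$. Its residual trace is that of $\chi^{-1}\oplus V\oplus\chi$, so these three simple $G^*$-modules are $\cA$-modules.

Choose $g_0$ in the inertia group at $p$ with $\cyc(g_0)=1+p$. By (S3), its eigenvalues along the flags are interpolated by elements of $\TT_M$. If $X$ is the first coordinate of $x$, their images in $\OO'$ are, in order,
\[(1+p)^{h_1},\dots,(1+p)^{h_n},\ (1+X)^{-1},\ 1,\ 1+X,\ (1+p)^{-h_n},\dots,(1+p)^{-h_1}.\]
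These are distinct. Lagrange interpolation gives idempotents $e_1,\dots,e_{2n+3}\in\cA$. Put $e=e_{n+1}$, $e'=e_{n+3}$ and $\varepsilon=1-e-e'$; they act as the projections onto $\chi^{-1}$, $\chi$ and $V$. After clearing denominators, the following identities can be checked at each $y$:
\begin{gather}
e_ige_i=\tr(e_ig)e_i,\qquad 2\tr(eg)\,e'ge=-e'g^{-1}\varepsilon ge\qquad(g\in G^*),\label{eq:orth}\\
e_ige=0\qquad(i>n+1,\ g\text{ in the ultrapower of }G_{\QQ_p}).\label{eq:flag}
\end{gather}
The second identity in \eqref{eq:orth} says that $g$ takes the isotropic line $\operatorname{im}e$ to an isotropic line. By the first, only one simple module of $\cA\otimes_\TT E'$ has $e_i\neq0$. So $\chi^{-1}$, $V$ and $\chi$ are all the simple modules.

Next, $(1-e)\cA e\ne0$. Indeed, at each $y$ the line $\operatorname{im}e$ is not stable under $G_\QQ$. If it were, $\rho_y$ would contain a finite order twist of a large power of $\cyc$, whereas the Satake parameters of a unitary representation of $G'(\QQ_\ell)$ have absolute value between $\ell^{-n-1}$ and $\ell^{n+1}$. Hence, with denominators cleared, $(1-e)\cA_Me$ is a faithful $\TT_M$-module. Its ultraproduct is faithful and finitely generated, and so survives localisation.

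The module $\cA e\otimes_\TT E'$ is generated by its $e$-part, which is a line. So $\chi^{-1}$ is its unique simple quotient and occurs once. By Nakayama's lemma the module is not simple. It therefore has a quotient $Y$ that is a non-split extension of $\chi^{-1}$ by $\chi$ or by $V$. In the first case $\varepsilon Y=0$, so \eqref{eq:orth} shows that $eY$ is stable, which is impossible. So $Y$ is an extension by $V$. A generator of $eY$ defines a cocycle $\kappa:G^*\to V\otimes\chi$ that is not a coboundary. The image of $\cA^*$ in $Y$ is a lattice, so after scaling $\kappa$ takes values in $T\otimes\OO'$. By \eqref{eq:flag}, its restriction at $p$ takes values in $T^+\otimes\OO'$.

\emph{Step 4: return to finite level.} Fix $m$. The rings $\cA_M\otimes_{\TT_M}\OO'/\varpi^m$ have bounded order, and their ultraproduct is $\cA^*\otimes_{\TT^*}\OO'/\varpi^m$. So $\kappa\bmod\varpi^m$ is the ultralimit of continuous functions $\kappa_M$ on $G_\QQ$, unramified outside $S\cup Q_M\cup\{p\}$. For all $M$ in some member of the ultrafilter, $\kappa_M$ is a cocycle in $T\otimes(\OO'/\varpi^m)(\theta_M)$ whose restriction at $p$ lies in the part coming from $T^+$.

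The local cohomology at $q\in Q_M$ is killed by $(\theta_M(\tau_q)-1)^2$. For $\ell\in S$, the complex $C_\ell$ has two terms, and its determinant is a non-zero element of $\Lambda$, which does not vanish at $x$. So for some $c'$ independent of $m$ and $M$, the class $\varpi^{c'}\kappa_M$ comes from $H^1(\cC_{Q_M}\otimes\OO'/\varpi^m)$. This group is killed by $\theta_M(a_{Q_M})$, which is $a_\infty(x)$ modulo $\varpi^m$ for large $M$. Thus $\varpi^{c'}a_\infty(x)\kappa$ is a coboundary modulo every $\varpi^m$. By compactness it is a coboundary, and so $a_\infty(x)=0$.
\end{proof}

\begin{proposition}\label{prop:div}
The element $a_\infty$ divides $L_\infty$ in $R$.
\end{proposition}
\begin{proof}
Since $[p]=\tau_r$, Theorem~\ref{thm:L}(2) gives $L_\infty\equiv-t_rL_\infty^\imp\pmod X$. We claim that $L^\imp_\infty(0)\ne0$. The complete $L$-value is non-zero by Lemma~\ref{lem:pi}. The factors at $p$ are non-zero by the stated properties of the $\xi_i(p)$. Each omitted Euler factor at $q_1,\dots,q_r$ is a unit times $1-\theta_0(\tau_0)^{p^b}$. This proves the claim.

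So the origin is a smooth point of $L_\infty=0$. Near it, this hypersurface is the graph $t_r=h(X,t_1,\dots,t_{r-1})$ of a convergent series. We have $h\ne0$, because $L_\infty(X,0)\ne0$ by \eqref{eq:axis} and Lemma~\ref{lem:pi}. By Proposition~\ref{prop:ribet}, $Xt_1\cdots t_ra_\infty$ vanishes on the graph near the origin. Hence $t_r-h$ divides $a_\infty$ in $E'[[X,t_1,\dots,t_r]]$. This ring is flat over $R$, so $(t_r-h)\cap R$ is a prime of height at most one. It contains $a_\infty$ and $L_\infty$, and by Lemma~\ref{lem:prime} it is generated by $a_\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}
We now let $\theta_0$ vary. Put $\nu=(\tau_0^{p^j}-1)/(\tau_0^{p^b}-1)$, regarded as a polynomial in $\tau_0$, and let $B=\OO[\Delta_{q_0}]/(\nu)$. The characters $\theta_0$ of order greater than $p^b$ embed $B$ in the product of the corresponding rings $\OO'$. The irreducible form $\Phi$ is not divisible by $t_0$, so $a_\infty$ is non-zero modulo the maximal ideal of $B$. Hence $B[[X,t_1,\dots,t_r]]/(a_\infty)$ is flat over $B$, and it embeds in the product of its specialisations at the $\theta_0$. By Proposition~\ref{prop:div}, $a_\infty$ divides $L_\infty$ over $B$.

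Set $t_1=\dots=t_r=0$ and use \eqref{eq:axis}. Since $1-\tau_0^{p^b}$ is not a zero divisor in $B$, we obtain
\[L_{\{q_0\}}\in(a_{\{q_0\}},\nu)\subset\Lambda[\Delta_{q_0}].\]
Next set $\tau_0=1$. By Theorem~\ref{thm:L}(1) and Lemma~\ref{lem:complex}, there is $u\in\Lambda$ with
\[\cP_{q_0}\,(L_\emptyset-ua_\emptyset)\in p^{j-b}\Lambda.\]
The element $[q_0]\in\Gamma$ is non-trivial, so $\cP_{q_0}$ is not divisible by $\varpi$. Therefore $L_\emptyset\in(a_\emptyset,p^{j-b})$. This statement no longer involves $q_0$, and $j$ was arbitrary. Hence $L_\emptyset\in a_\emptyset\Lambda$.

Since $L_\emptyset\ne0$, we have $a_\emptyset\ne0$. By Lemma~\ref{lem:complex}, $\Sel(\QQ_\infty,A^*)^\vee$ is the cokernel of a square matrix of determinant $a_\emptyset$. It is therefore torsion, with characteristic ideal $(a_\emptyset)$.\qed

\end{document}
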